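\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{corol}[theor]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\double}[2]{\{\!\!\{#1,#2\}\!\!\}}
\newcommand{\triple}[3]{\{\!\!\{#1,#2,#3\}\!\!\}}

\begin{document}

\title[Poisson structures characterize Fuchsian groups]{Poisson structures on representation spaces\\ characterize Fuchsian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a finitely generated group with positive first $\ell^2$-Betti number. We prove that if the cup product evaluated on a class in $H_2(\Gamma;\RR)$ makes the first $\ell^2$-cohomology of $\Gamma$ a symplectic Hilbert space, then $\Gamma$ is a cocompact Fuchsian group up to a finite kernel. This is a converse to Goldman's construction of symplectic moduli spaces, and it contains Gromov's theorem on K\"ahler groups. We also show that a finitely generated group carries a quasi-Poisson double bracket of the type constructed by Massuyeau and Turaev only if it is a free product of cyclic groups. Both results come from the fact that the Jacobi identity turns a bivector on $\ell^2$-cohomology into the operator of integration on a circle.
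\end{abstract}

\maketitle

\section{Introduction}

The representation spaces of the fundamental group of an oriented surface owe their Poisson geometry to the intersection of curves. For a closed surface, W. Goldman \cite{Go1} expressed the symplectic form of the moduli space as a cup product evaluated on the fundamental class, and in \cite{Go2} he computed the inverse bivector from the crossings of loops. For a surface with boundary and fundamental group $\pi$, G. Massuyeau and V. Turaev \cite{MT} lifted this bivector to a quasi-Poisson structure on $\Hom(\pi,\GL_N)$. They derive it, for all $N$ at once, from a Fox pairing in the group algebra of $\pi$ whose double bracket is quasi-Poisson in the sense of M. Van den Bergh \cite{VdB}. Their construction extends to Fuchsian groups with torsion.

Once stated algebraically, neither construction mentions a surface. Fox pairings make sense in any group algebra. Likewise, Y. Karshon \cite{Ka} showed that any group $\Gamma$ and any class $z\in H_2(\Gamma;\RR)$ give a closed $2$-form $\omega_z$ on the moduli spaces of representations of $\Gamma$, and that this form is symplectic for K\"ahler groups. This raises the question of which groups have the Poisson geometry of a surface.

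In this paper we show that the answer is: the Fuchsian groups. More precisely, let $\Gamma$ be a finitely generated group whose first $\ell^2$-Betti number $b_1^{(2)}(\Gamma)$ is positive. The form $\omega_z$ is defined on the first cohomology of $\Gamma$ with coefficients in any orthogonal representation. Our main theorem says that if it is symplectic for the single representation $\ell^2\Gamma$, then the quotient of $\Gamma$ by a finite normal subgroup is a cocompact Fuchsian group. We assume neither a finite presentation nor any bound on the cohomological dimension or on the torsion. For a finitely presented residually finite group, it suffices that the forms $\omega_z$ on the moduli spaces of unitary representations be nondegenerate uniformly in the rank. Our second theorem is the corresponding converse for surfaces with boundary: a finitely generated group has a quasi-Poisson Fox pairing if and only if it is one of the groups treated in \cite{MT}.

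The closest earlier results are two classical characterizations of surface groups. M. Gromov \cite{Gr} proved that a K\"ahler group with $b_1^{(2)}>0$ is commensurable with a surface group; see also \cite{ABR}. His proof constructs a holomorphic map to a curve. B. Eckmann, P. Linnell and H. M\"uller \cite{EM,EL} proved that Poincar\'e duality groups of dimension two are surface groups, and B. Bowditch \cite{Bo} extended this to rational coefficients. Our main theorem contains Gromov's theorem, as well as the case $b_1^{(2)}>0$ of the orientable duality theorems. It shows that the only thing needed from either the complex structure or the duality is the nondegeneracy of one bilinear form. In particular, Gromov's conclusion holds for all closed symplectic manifolds having the $L^2$ hard Lefschetz property in degree one.

The proofs proceed in two steps. First, we consider a bivector on the first $\ell^2$-cohomology of $\Gamma$ and transport it to the boundary of a random walk, where it becomes a compact skew-adjoint operator. The Jacobi identity says that products of eigenfunctions of this operator are eigenfunctions. This forces the eigenfunctions to be the powers of a single function with values in the circle, and $\Gamma$ acts on this circle as a convergence group. The theorem of P. Tukia \cite{Tuk}, D. Gabai \cite{Ga}, and A. Casson and D. Jungreis \cite{CJ} then applies. Second, we derive such a bivector from a symplectic cup product and from a quasi-Poisson Fox pairing.

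Some of the ingredients are familiar in the opposite direction, where the surface is given. The symplectic Hilbert space of a hyperbolic surface is the space $H^{1/2}(S^1)/\RR$ studied by S. Nag and D. Sullivan \cite{NS}, and its symplectic form is a cyclic cocycle in the sense of A. Connes \cite{Co}. Harmonic functions were used by I. Benjamini and O. Schramm \cite{BS} to attach a circle to a planar graph. The relation between linking numbers on a circle and the Jacobi identity underlies F. Labourie's swapping algebra \cite{La}.

The paper is organized as follows. We state the main theorems in Section~\ref{main}. Section~\ref{dirichlet} collects facts about Dirichlet functions and random walks. In Section~\ref{circle} we introduce Poisson bivectors and construct the circle. The two main theorems are proved in Sections~\ref{symplectic} and~\ref{fox}, and Section~\ref{applications} contains applications and remarks.

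Throughout the paper, $\Gamma$ is a finitely generated group and $S\subset\Gamma\setminus\{1\}$ is a finite symmetric generating set. Functions and Hilbert spaces are real unless stated otherwise. A \emph{Fuchsian group} is a discrete subgroup of $\PSL_2(\RR)$. We shall use that a finitely generated Fuchsian group is either cocompact, and then has one end, or is a free product of cyclic groups.

\section{Forms, pairings and the main theorems}\label{main}

\subsection{The forms $\omega_z$}\label{forms}
Let $V$ be a Hilbert space with an orthogonal action of $\Gamma$. A \emph{cocycle} is a map $\alpha:\Gamma\to V$ with $\alpha(gh)=\alpha(g)+g\alpha(h)$. Cocycles form a Hilbert space for the norm $\|\alpha\|^2=\sum_{s\in S}\|\alpha(s)\|^2$. Its quotient by the closure of the coboundaries is the \emph{reduced cohomology} $\overline H^1(\Gamma;V)$, which we endow with the quotient norm.

Represent $z\in H_2(\Gamma;\RR)$ by a finite cycle $\sum_j c_j[g_j|h_j]$ of the bar complex. The cup product evaluated on $z$ is
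\begin{equation}\label{cup}
\omega_z(\alpha,\beta)=\sum_j c_j\,\langle\alpha(g_j),g_j\beta(h_j)\rangle .
\end{equation}
This is a bounded skew-symmetric form on $\overline H^1(\Gamma;V)$ which depends only on $z$. Set
$$
\kappa_z(V)=\inf_{\|\alpha\|=1}\ \sup_{\|\beta\|=1}\ \omega_z(\alpha,\beta),
$$
where $\alpha,\beta\in\overline H^1(\Gamma;V)$, with $\kappa_z(V)=\infty$ if this space is zero. By skew-symmetry, $\kappa_z(V)>0$ exactly when $\omega_z$ induces an isomorphism of $\overline H^1(\Gamma;V)$ onto its dual. We then say that $\omega_z$ is \emph{symplectic}.

Two choices of $V$ matter here. A homomorphism $\rho:\Gamma\to U(N)$ gives the adjoint representation $\mathfrak u(N)_\rho$, with inner product $-\tr(XY)$. Its first cohomology is the infinitesimal deformation space of $\rho$, and $\omega_z$ is the form of Goldman and Karshon. For the regular representation, $\overline H^1(\Gamma;\ell^2\Gamma)$ is nonzero if and only if $b_1^{(2)}(\Gamma)>0$. In that case $\Gamma$ is not amenable; see \cite{CG,BV}.

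\subsection{Fox pairings}\label{pairings}
We recall the definitions of \cite[Sections 4--6]{MT} in the case of a group algebra over a field $\kk$. A \emph{Fox pairing} is a bilinear map $\eta:\kk\Gamma\times\kk\Gamma\to\kk\Gamma$ such that
\begin{equation}\label{foxrule}
\eta(aa',b)=\eta(a,b)+a\,\eta(a',b),\qquad \eta(a,bb')=\eta(a,b)\,b'+\eta(a,b')
\end{equation}
for all $a,a',b,b'\in\Gamma$. It is \emph{skew-symmetric} if $\eta(a,b)=-a\,\overline{\eta(b,a)}\,b$ for all $a,b\in\Gamma$, where the bar is the linear extension of $g\mapsto g^{-1}$. Write $\eta(a,b)_g$ for the coefficient of $g$ in $\eta(a,b)$. The \emph{double bracket} of a skew-symmetric Fox pairing is given on $a,b\in\Gamma$ by
\begin{equation}\label{dbl}
\double ab=\sum_{g\in\Gamma}\eta(a,b)_g\ bg^{-1}a\otimes g .
\end{equation}
Put $\double a{x\otimes y}_L=\double ax\otimes y$ and $\theta(x\otimes y\otimes w)=w\otimes x\otimes y$. The associated \emph{triple bracket} is
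$$
\triple abc=\double a{\double bc}_L+\theta\,\double b{\double ca}_L+\theta^2\,\double c{\double ab}_L .
$$
We call $\eta$ \emph{quasi-Poisson} if it is skew-symmetric and, for all $a,b,c\in\Gamma$,
\begin{equation}\label{qP}
\begin{split}
\triple abc={}& a\otimes1\otimes bc+1\otimes ab\otimes c+ca\otimes b\otimes1+c\otimes a\otimes b\\
&-1\otimes a\otimes bc-a\otimes b\otimes c-ca\otimes1\otimes b-c\otimes ab\otimes1 .
\end{split}
\end{equation}
Such a pairing induces quasi-Poisson brackets on the coordinate algebras of all the spaces $\Hom(\Gamma,\GL_N)$.

\subsection{Main theorems}

\begin{theor}\label{thmA}
Let $\Gamma$ be a finitely generated group with $b_1^{(2)}(\Gamma)>0$ and let $z\in H_2(\Gamma;\RR)$. The following conditions are equivalent:
\begin{itemize}
\item[(i)] $z\neq0$, and the quotient of $\Gamma$ by some finite normal subgroup is a cocompact Fuchsian group;
\item[(ii)] $\inf_V\kappa_z(V)>0$, where $V$ runs over all orthogonal representations of $\Gamma$;
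\item[(iii)] $\omega_z$ is symplectic on $\overline H^1(\Gamma;\ell^2\Gamma)$.
\end{itemize}
If $\Gamma$ is finitely presented and residually finite, then they are also equivalent to
\begin{itemize}
\item[(iv)] $\inf_\rho\kappa_z(\mathfrak u(N)_\rho)>0$, where $\rho$ runs over the homomorphisms $\Gamma\to U(N)$ with finite image, for all $N\geq1$.
\end{itemize}
\end{theor}

\begin{theor}\label{thmB}
Let $\Gamma$ be a finitely generated group and let $\kk$ be a field of characteristic different from $2$. Then $\kk\Gamma$ has a quasi-Poisson Fox pairing if and only if $\Gamma$ is a free product of cyclic groups.
\end{theor}

The implication (i)$\Rightarrow$(ii) in Theorem~\ref{thmA} is Poincar\'e duality, and the ``if'' part of Theorem~\ref{thmB} is proved in \cite{MT}. The opposite implications will be deduced from Theorem~\ref{thmC} below.

\section{Dirichlet functions and random walks}\label{dirichlet}

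In this section and the next one, $\Gamma$ is not amenable. The material of this section is essentially standard; see \cite{BV,ALP}.

\subsection{The space $\HH$}\label{spaceH}
Let $E=\Gamma\times S$ be the set of oriented edges of the Cayley graph, the edge $(x,s)$ going from $x$ to $xs$. For $f:\Gamma\to\RR$ set $df(x,s)=f(xs)-f(x)$. Let $D$ be the space of \emph{Dirichlet functions}, that is, of functions $f$ with $df\in\ell^2(E)$. Then $dD$ is closed in $\ell^2(E)$, because it is defined by the vanishing of sums along closed paths.

Let $\Gamma$ act on $\ell^2\Gamma$ by right translations. Each $f\in D$ defines the cocycle $g\mapsto f(\,\cdot\,g)-f$. This identifies $dD$ isometrically with the space of all cocycles, and $d\ell^2\Gamma$ with the coboundaries.

The operator $Mf(x)=|S|^{-1}\sum_sf(xs)$ has norm less than $1$ on $\ell^2\Gamma$ by Kesten's theorem \cite{Ke}. If $f\in D$, then $(1-M)f\in\ell^2\Gamma$. Hence $f$ is uniquely the sum of an element of $\ell^2\Gamma$ and of a \emph{harmonic} function, that is, a function fixed by $M$. Summation by parts shows that the differentials of the two summands are orthogonal. Thus $\overline H^1(\Gamma;\ell^2\Gamma)$ is identified with
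$$
\HH=\{df: f\in D,\ Mf=f\}\subset\ell^2(E).
$$
Let $P:\ell^2(E)\to\HH$ be the orthogonal projection, and write $[f]=P\,df$ for $f\in D$.

The group $\Gamma$ acts on functions by the left translations $(gf)(x)=f(g^{-1}x)$. This gives an orthogonal action on $\ell^2(E)$ which preserves $\HH$. If $(g_n)$ is a sequence of distinct elements of $\Gamma$, then
\begin{equation}\label{mixing}
g_nh\longrightarrow0\quad\text{weakly, for every }h\in\HH ,
\end{equation}
since this holds for finitely supported elements of $\ell^2(E)$.

\subsection{Boundary values}
Let $X=(X_n)_{n\geq0}$ be the simple random walk on $\Gamma$: here $X_0=1$ and the increments $X_n^{-1}X_{n+1}$ are independent and uniform in $S$. The expected number of visits to $x$ is $G(x)$, where $G=(1-M)^{-1}\delta_1$. The function $G$ is positive and lies in $\ell^2\Gamma$.

Let $(B,\nu)$ be the Poisson boundary of the walk \cite{KV}. Functions on $B$ are the shift-invariant functions of the path, and $\Gamma$ acts on $B$ through left translation of paths. We have $\nu=|S|^{-1}\sum_ss_*\nu$. Therefore $g_*\nu=r_g\,\nu$ for all $g\in\Gamma$, where the function $r_g$ is bounded above and below by positive constants. Let $L^2_0$ be the space of functions in $L^2(B,\nu)$ with zero integral. All integrals over $B$ are taken with respect to $\nu$.

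\begin{lemma}\label{boundary}
For $f\in D$, the limit $\widehat f=\lim_nf(X_n)$ exists almost surely and belongs to $L^2(B,\nu)$. It vanishes if $f\in\ell^2\Gamma$. The operator
$$
J:\HH\longrightarrow L^2_0,\qquad J[f]=\widehat f-\int\widehat f,
$$
is injective and compact, and it is bounded as a map to $L^4(B,\nu)$.
\end{lemma}

\begin{proof}
If $f\in\ell^2\Gamma$, then $\EE\sum_nf(X_n)^2=\sum_xG(x)f(x)^2$ is finite, so that $f(X_n)\to0$. We may thus assume that $f$ is harmonic. Then $f(X_n)$ is a martingale. Put $q_n=(f(X_{n+1})-f(X_n))^2$ and $Q=\sum_nq_n$. We have
$$
\EE Q=|S|^{-1}\sum_{x,s}G(x)\,df(x,s)^2\leq C\|df\|^2,\qquad C=\|G\|_\infty .
$$
So the martingale converges almost surely and in $L^2$, and
$$
\|J[f]\|^2=\EE Q=|S|^{-1}\,\big\|\sqrt G\,df\big\|^2 .
$$
Since $G$ is positive and tends to zero at infinity, multiplication by $\sqrt G$ is injective and compact on $\ell^2(E)$. Hence $J$ is injective and compact.

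The bound $\EE Q\leq C\|df\|^2$ holds for the walk started at any point, and $q_n\leq\|df\|^2$. Since $Q^2\leq2\sum_nq_n(q_n+\sum_{m>n}q_m)$, the Markov property gives
$$
\EE Q^2\leq2(1+C)\|df\|^2\,\EE Q\leq2C(1+C)\|df\|^4 .
$$
By Burkholder's inequality \cite{Bu}, $\int(J[f])^4$ is at most a universal multiple of $\EE Q^2$. This proves the last claim.
\end{proof}

The map $f\mapsto\widehat f$ is $\Gamma$-equivariant. Consequently, for $g\in\Gamma$, $h\in\HH$ and $\varphi\in L^2_0$,
\begin{equation}\label{equivariance}
J(gh)=g\,Jh+\text{constant},\qquad g\,J^*\varphi=J^*(r_g\cdot g\varphi).
\end{equation}
For the second formula, note that $r_g\cdot g\varphi$ has zero integral and that
$$
\langle gJ^*\varphi,[f]\rangle=\int\varphi\cdot g^{-1}\widehat f=\int r_g\cdot g\varphi\cdot\widehat f .
$$

\section{Poisson bivectors and the circle}\label{circle}

\subsection{Poisson bivectors}
A \emph{bivector} on $\HH$ is a bounded skew-adjoint operator $\Pi:\HH\to\HH$ commuting with $\Gamma$. Its \emph{boundary operator} is
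$$
A=J\,\Pi\,J^*:L^2_0\longrightarrow L^2_0 .
$$
We say that $\Pi$ is \emph{Poisson} if, for all bounded $\varphi_1,\varphi_2,\varphi_3\in L^2_0$,
\begin{equation}\label{jacobi}
\int\big(\varphi_1\,A\varphi_2\,A\varphi_3+\varphi_2\,A\varphi_3\,A\varphi_1+\varphi_3\,A\varphi_1\,A\varphi_2\big)=0 .
\end{equation}
Since $A$ is skew-adjoint, the left-hand side does not change if constants are added to the functions $A\varphi_k$. We refer to \eqref{jacobi} as the \emph{Jacobi identity}; Sections~\ref{symplectic} and~\ref{fox} justify the name. It is a form of the identity of G. Baxter \cite{Ba}. The model is the operator $\partial^{-1}$ taking a function of zero mean on $S^1$ to its primitive of zero mean. For this operator, the integrand in \eqref{jacobi} is the derivative of a product.

\begin{theor}\label{thmC}
Let $\Gamma$ be a finitely generated non-amenable group. If $\HH$ has a nonzero Poisson bivector, then the quotient of $\Gamma$ by some finite normal subgroup is a Fuchsian group.
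\end{theor}

We fix a nonzero Poisson bivector $\Pi$ until the end of this section, and we extend all operators $\CC$-linearly to complex-valued functions.

\subsection{Eigenfunctions}
We first show that $A$ is the model operator, by an argument reminiscent of the Halmos--von Neumann theory of discrete spectrum. Let $S^1\subset\CC$ be the unit circle. Suppose that a map $u:B\to S^1$ carries $\nu$ to the normalized Lebesgue measure. For $\varphi\in L^2(B,\nu)$, we then denote by $\varphi^\flat$ the function on $S^1$ such that $\varphi^\flat\circ u$ is the conditional expectation of $\varphi$ given $u$.

\begin{lemma}\label{eigen}
After multiplying $\Pi$ by a positive constant, there is a measurable map $u:B\to S^1$ carrying $\nu$ to the normalized Lebesgue measure and such that
\begin{equation}\label{primitive}
A\varphi=(\partial^{-1}\varphi^\flat)\circ u\qquad\text{for all }\varphi\in L^2_0 .
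\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{boundary}, the operator $A$ is compact and maps $L^2_0$ boundedly to $L^4$. Hence \eqref{jacobi} extends by continuity to all $\varphi_k\in L^2_0$. Since $J$ is injective, $J^*$ has dense range, so that $A\neq0$.

For a real number $\lambda\neq0$, set
$$
V_\lambda=\{v\in L^2_0:\ v=i\lambda Av\}\subset L^4,
$$
and let $V_0$ be the space of constant functions. These spaces are mutually orthogonal and $\overline{V_\lambda}=V_{-\lambda}$. The set $\Lambda=\{\lambda:V_\lambda\neq0\}$ contains a nonzero number, and it meets each bounded interval in a finite set.

We claim that $V_\lambda V_\mu\subset V_{\lambda+\mu}$. This is obvious if $\lambda\mu=0$. Otherwise, let $v\in V_\lambda$, $v'\in V_\mu$ and $\varphi\in L^2_0$. Applying \eqref{jacobi} to $\varphi,v,v'$ and multiplying by $-\lambda\mu$, we obtain
$$
\int\varphi\,vv'+i(\lambda+\mu)\int vv'\,A\varphi=0 .
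$$
Put $w=vv'-\int vv'\in L^2_0$. As $A$ is skew-adjoint and $\varphi$ is arbitrary, the last formula says that $w=i(\lambda+\mu)Aw$. If $\lambda+\mu=0$, then $w=0$ and $vv'$ is constant. If $\lambda+\mu\neq0$, then $\int vv'=0$ by orthogonality, and $vv'=w\in V_{\lambda+\mu}$. This proves the claim.

It follows that $v\,\overline{v'}$ is constant for all $v,v'\in V_\lambda$. So a nonzero element of $V_\lambda$ has constant modulus and spans $V_\lambda$. Products of such elements are nonzero, so that $\Lambda$ is a subgroup of $\RR$. It is discrete and nontrivial, and after rescaling $\Pi$ we have $\Lambda=\ZZ$.

Pick $u\in V_1$ with $|u|=1$. Then $V_n=\CC u^n$ for all $n\in\ZZ$. Since $\int u^n=0$ for $n\neq0$, the map $u$ carries $\nu$ to the Lebesgue measure. We have $Au^n=u^n/(in)$ for $n\neq0$. By the spectral theorem, $A$ vanishes on the orthogonal complement of the functions $u^n$. This is \eqref{primitive}.
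\end{proof}

\subsection{The action on the circle}
From now on, $\Pi$ and $u$ are as in Lemma~\ref{eigen}. Set $h=i\,\Pi J^*u$, so that $Jh=u$.

\begin{lemma}\label{action}
There is an action $g\mapsto\tau_g$ of $\Gamma$ on $S^1$ by orientation-preserving homeomorphisms such that $u(gb)=\tau_g(u(b))$ for all $g\in\Gamma$ and almost all $b\in B$.
\end{lemma}

\begin{proof}
Let $g\in\Gamma$. Since $\Pi$ commutes with $g$, formulas \eqref{equivariance} give
$$
gu=J(gh)+\text{constant}=iA(r_g\cdot gu)+\text{constant}.
$$
By \eqref{primitive}, we have $gu=w\circ u$ for an absolutely continuous function $w$ on $S^1$, and $|w|=1$. The derivative of $w$ with respect to the angle is
$$
w'=i\,(r_g\cdot gu)^\flat=i\,r_g^\flat\,w ,
$$
where the second equality holds because $gu$ is a function of $u$. Therefore
$$
w(e^{it})=w(1)\exp\Big(i\int_0^tr_g^\flat(e^{is})\,ds\Big).
$$
The function $r_g^\flat$ is positive and has mean $1$. So $w$ is an orientation-preserving homeomorphism of $S^1$, which we denote by $\tau_{g^{-1}}$. The equality $\tau_{gg'}=\tau_g\tau_{g'}$ holds almost everywhere, and hence everywhere.
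\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}
A group of orientation-preserving homeomorphisms of $S^1$ is a \emph{convergence group} if every sequence of distinct elements has a subsequence $(\tau_n)$ with the following property: for some $a,b\in S^1$, we have $\tau_n\to a$ locally uniformly on $S^1\setminus\{b\}$ and $\tau_n^{-1}\to b$ locally uniformly on $S^1\setminus\{a\}$. By \cite{Tuk,Ga,CJ}, every convergence group is topologically conjugate to a Fuchsian group.

Let $(g_n)$ be a sequence of distinct elements of $\Gamma$, and put $\tau_n=\tau_{g_n}$. By \eqref{mixing} and the compactness of $J$, the norm of $J(g_n^{-1}h)$ tends to zero. This function differs from $g_n^{-1}u=\tau_n\circ u$ by a constant. After passing to a subsequence, the maps $\tau_n$ thus converge in $L^2(S^1)$ to a constant $a\in S^1$. We may also assume that $\tau_n^{-1}(-a)$ converges to a point $b$.

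Let $U$ be an open arc containing $a$ but not $-a$. The set $\tau_n^{-1}(S^1\setminus U)$ is an arc containing $\tau_n^{-1}(-a)$, and its length tends to zero. So these arcs shrink to $b$. As $U$ is arbitrarily small, this gives both convergence statements above.

In particular, the kernel of $g\mapsto\tau_g$ contains no infinite sequence of distinct elements. So the kernel is finite and the image is a convergence group. \qed

\section{From symplectic forms to Poisson bivectors}\label{symplectic}

In this section, $b_1^{(2)}(\Gamma)>0$ and $z\in H_2(\Gamma;\RR)$ is represented by $\sum_jc_j[g_j|h_j]$.

\subsection{A Stokes formula}
For $f,f'\in D$, we write $\omega(f,f')=\omega_z([f],[f'])$. By \eqref{cup},
$$
\omega(f,f')=\sum_jc_j\sum_{x\in\Gamma}\big(f(xg_j)-f(x)\big)\big(f'(xg_jh_j)-f'(xg_j)\big).
$$
The next lemma plays the role of the closedness of the form $\omega_z$.

\begin{lemma}\label{stokes}
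Let $f=(f_1,f_2,f_3)\in D^3$ and let $F:\RR^3\to\RR$ be a smooth function with compact support. Then the functions $a_k=(\partial_kF)\circ f$ lie in $D$, and
$$
\omega(f_1,a_1)+\omega(f_2,a_2)+\omega(f_3,a_3)=0 .
$$
\end{lemma}

\begin{proof}
The first claim holds because $\partial_kF$ is Lipschitz. For $x,y\in\Gamma$, set
$$
\beta(x,y)=F(f(y))-F(f(x))-\sum_ka_k(x)\big(f_k(y)-f_k(x)\big).
$$
By Taylor's formula, $|\beta(x,y)|$ is at most a constant times $|f(y)-f(x)|^2$. So the series $\overline\beta(g)=\sum_x\beta(x,xg)$ converges absolutely for each $g\in\Gamma$. A direct computation gives
$$
\beta(y,w)-\beta(x,w)+\beta(x,y)=-\sum_k\big(a_k(y)-a_k(x)\big)\big(f_k(w)-f_k(y)\big).
$$
Substitute $y=xg_j$ and $w=xg_jh_j$, multiply by $c_j$, and sum over $x$ and $j$. We get
$$
-\sum_k\omega(a_k,f_k)=\sum_jc_j\big(\overline\beta(h_j)-\overline\beta(g_jh_j)+\overline\beta(g_j)\big).
$$
The right-hand side vanishes because $\sum_jc_j[g_j|h_j]$ is a cycle. The lemma follows since $\omega$ is skew-symmetric.
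\end{proof}

\begin{lemma}\label{inverse}
If $\omega_z$ is symplectic on $\HH$, then the operator $\Pi$ defined by
$$
\omega_z(\Pi h,h')=\langle h,h'\rangle\qquad\text{for all }h,h'\in\HH
$$
is a nonzero Poisson bivector.
\end{lemma}

\begin{proof}
The form $\omega_z$ is skew-symmetric and invariant under left translations. So $\Pi$ is a bivector, and it is nonzero because $\HH\neq0$. Let $\varphi_1,\varphi_2,\varphi_3\in L^2_0$ be bounded. Choose $f_k\in D$ with $[f_k]=\Pi J^*\varphi_k$ and $\widehat{f_k}=A\varphi_k$. For every $a\in D$,
$$
\omega(f_k,a)=\langle J^*\varphi_k,[a]\rangle=\int\varphi_k\,\widehat a .
$$
Taking boundary values commutes with composition by continuous functions. Hence Lemma~\ref{stokes} gives
$$
\sum_k\int\varphi_k\cdot(\partial_kF)(A\varphi_1,A\varphi_2,A\varphi_3)=0
$$
for each smooth compactly supported $F$. Take $F(t)=t_1t_2t_3\,\chi(t/n)$, where $\chi$ is smooth, compactly supported and equal to $1$ near the origin. Then $|\partial_kF(t)|\leq C|t|^2$ with $C$ independent of $n$. Letting $n\to\infty$, we obtain \eqref{jacobi} by dominated convergence.
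\end{proof}

\subsection{Passing to finite quotients}
We use W. L\"uck's approximation theorem \cite{Lu} in the following form. Let $\Gamma_n$ be a decreasing sequence of normal subgroups of finite index in $\Gamma$ with trivial intersection, and put $Q_n=\Gamma/\Gamma_n$. Let $\Delta$ be a square matrix over $\ZZ\Gamma$, and let $\Delta_n$ be the induced operator on a power of $\RR Q_n$. Then $(\dim\ker\Delta_n)/|Q_n|$ converges to the von Neumann dimension of the kernel of $\Delta$ on the corresponding power of $\ell^2\Gamma$.

\begin{lemma}\label{approx}
If $\Gamma$ is finitely presented and $\kappa_z(\RR Q_n)\geq\kappa>0$ for all $n$, then $\kappa_z(\ell^2\Gamma)\geq\kappa$.
\end{lemma}

\begin{proof}
Choose a finite presentation on the generators $S$, and let $\Delta$ be the Laplacian on $1$-cochains of the presentation complex. This is an $S\times S$ matrix over $\ZZ\Gamma$. For each $V$, its kernel in $V^S$ consists of the cocycles orthogonal to the coboundaries, and is isometric to $\overline H^1(\Gamma;V)$. Expanding \eqref{cup} by the cocycle identity, we find a matrix $\Omega$ over $\RR\Gamma$, independent of $V$, such that $\omega_z(\alpha,\beta)=\langle\Omega\alpha,\beta\rangle$ on cocycles.

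Let $P$ and $P_n$ be the projections onto $\ker\Delta$ and $\ker\Delta_n$. Denote by $\tr$ the von Neumann trace, and by $\tr_n$ the ordinary trace divided by $|Q_n|$. For every matrix over $\RR\Gamma$, the traces $\tr_n$ eventually agree with $\tr$. Let $C$ bound the norms of $\Delta$ and all $\Delta_n$, and put $p_m(t)=(1-t/C)^m$. By L\"uck's theorem,
$$
\tr_n\big((p_m(\Delta_n)-P_n)^2\big)=\tr_n\big(p_m(\Delta_n)^2\big)-\tr_nP_n
\ \xrightarrow[n\to\infty]{}\ \tr\big((p_m(\Delta)-P)^2\big),
$$
and the limit tends to zero as $m\to\infty$. All the operators involved are uniformly bounded. By the Cauchy--Schwarz inequality, the trace of each word in $P_n,\Omega_n,\Omega_n^*$ therefore converges to the trace of the same word in $P,\Omega,\Omega^*$.

Set $T=P\Omega P$ and $R=T^*T+\kappa^2(1-P)$, and define $R_n$ in the same way. The hypothesis says that $R_n\geq\kappa^2$. The moments of $R_n$ converge to those of $R$, so the spectral measure of $R$ with respect to $\tr$ is supported in $[\kappa^2,\infty)$. As the trace is faithful, $R\geq\kappa^2$, which is the claim.
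\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}\label{proofA}
Assume (i). Then $\Gamma$ acts properly and cocompactly on the hyperbolic plane, preserving the orientation, and $z$ is a nonzero multiple of the fundamental class. The real cellular chains of an invariant triangulation form a finite resolution of $\RR$ by finitely generated projective $\RR\Gamma$-modules. The cap product with $z$ is a chain homotopy equivalence between the dual of this resolution and the resolution itself. This equivalence, its inverse, the homotopies, and the comparison maps with cocycles are given by finitely many matrices over $\RR\Gamma$. Their norms on an orthogonal representation $V$ are bounded independently of $V$. This gives (ii). Clearly, (ii) implies (iii) and (iv).

Assume (iii). By Lemma~\ref{inverse} and Theorem~\ref{thmC}, there is a finite normal subgroup $K$ such that $\Gamma/K$ is Fuchsian. Since $\HH\neq0$, we have $z\neq0$. Therefore $H_2(\Gamma/K;\RR)\cong H_2(\Gamma;\RR)\neq0$, and $\Gamma/K$ is not a free product of cyclic groups. So it is cocompact, which gives (i).

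Finally, assume that $\Gamma$ is finitely presented and residually finite and that (iv) holds. Let $Q$ be a finite quotient of $\Gamma$, and let $\rho$ be the sum of the complex regular representation of $Q$ and the trivial one-dimensional representation. The off-diagonal block of $\mathfrak u(N)_\rho$ contains $\RR Q$ as an orthogonal summand. Both the norm and $\omega_z$ split along orthogonal summands, so that $\kappa_z(\RR Q)\geq\kappa_z(\mathfrak u(N)_\rho)$. Lemma~\ref{approx} now gives (iii). \qed

\section{From Fox pairings to Poisson bivectors}\label{fox}

In this section, $\kk$ is a field of characteristic different from $2$ and $\eta$ is a quasi-Poisson Fox pairing in $\kk\Gamma$.

\subsection{A circular order}
For $x,y,v,w\in\Gamma$, let $I(x,y;v,w)\in\kk$ be the coefficient of $1$ in $x\,\eta(x^{-1}y,v^{-1}w)\,w^{-1}$. One may think of it as the intersection number of a path from $x$ to $y$ with a path from $v$ to $w$. The function $I$ is invariant under left translations. By \eqref{foxrule}, it is additive under concatenation in each of the pairs $(x,y)$ and $(v,w)$. By the skew-symmetry of $\eta$, it changes sign when the two pairs are exchanged. Thus $\sigma(a,b)=I(1,a;1,b)=\eta(a,b)_b$ is a skew-symmetric function with $\sigma(1,\cdot)=0$, and
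\begin{equation}\label{Isigma}
I(x,y;v,w)=\sigma(y,w)-\sigma(x,w)-\sigma(y,v)+\sigma(x,v).
\end{equation}
Since $\eta(a,b)$ is a finite sum, we have the following property:
\begin{equation}\label{finite}
\text{for fixed $a,b\in\Gamma$, only finitely many $v$ satisfy $I(1,a;v,vb)\neq0$.}
\end{equation}

\begin{lemma}\label{order}
There is a total order on $\Gamma\setminus\{1\}$ such that $\sigma(a,b)=1$ whenever $a<b$.
\end{lemma}

\begin{proof}
Let $a,b,c\in\Gamma\setminus\{1\}$. We compare the coefficients of $a\otimes b\otimes c$ in \eqref{qP}. By \eqref{dbl}, the only term of $\double bc$ with second factor $c$ is $\sigma(b,c)\,b\otimes c$. So the coefficient in $\double a{\double bc}_L$ is $\sigma(a,b)\sigma(b,c)$. The other two terms of the triple bracket are treated in the same way. On the right-hand side of \eqref{qP}, only $-a\otimes b\otimes c$ and $c\otimes a\otimes b$ can contribute. Hence, unless $a=b=c$,
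\begin{equation}\label{YB}
\sigma(a,b)\sigma(b,c)+\sigma(b,c)\sigma(c,a)+\sigma(c,a)\sigma(a,b)=-1 .
\end{equation}
Taking $c=a\neq b$ gives $\sigma(a,b)=\pm1$. For distinct $a,b,c$, formula \eqref{YB} shows that $\sigma(a,b)$, $\sigma(b,c)$, $\sigma(c,a)$ are not all equal, since $3\neq-1$ in $\kk$. This is transitivity.
\end{proof}

Close up this total order into a circular order on $\Gamma$ by inserting $1$ between its two ends. Let $o(x,y,w)\in\{0,1,-1\}$ be the orientation of a triple, with value $0$ when two of the points coincide. In $\kk$, we have
$$
o(x,y,w)=\sigma(x,y)+\sigma(y,w)+\sigma(w,x)=I(x,y;x,w).
$$
So the circular order is invariant under left translations. Formula \eqref{Isigma} becomes
\begin{equation}\label{linking}
I(x,y;v,w)=o(x,y,w)-o(x,y,v).
\end{equation}
The integer on the right has absolute value at most $2$, so it vanishes if and only if its image in $\kk$ does. From now on we regard $\sigma$ and $I$ as integer-valued functions. All the properties above remain valid.

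\begin{lemma}\label{ends}
If $\Gamma$ is not cyclic, then it has more than one end and no nontrivial finite normal subgroup.
\end{lemma}

\begin{proof}
Two distinct points $x,y\in\Gamma$ bound two arcs. By \eqref{finite} and \eqref{linking}, only finitely many edges of the Cayley graph leave each of these arcs. If both arcs are infinite for some $x,y$, then $\Gamma$ has more than one end. Otherwise, any two points are joined by a finite chain of immediate neighbors in the circular order. By invariance, there is then an element $t$ such that $xt$ is the successor of $x$ for all $x$, and $t$ generates $\Gamma$. This proves the first claim.

Let $K\neq\{1\}$ be a finite normal subgroup, and let $k$ be the successor of $1$ in $K$. Write $(x,y)$ for the open arc going from $x$ to $y$. The arcs $(h,hk)$ with $h\in K$ partition $\Gamma\setminus K$, and they are the left translates of $(1,k)$ by the elements of $K$. As $\Gamma$ is infinite, so is the arc $(1,k)$. If $v\in(1,k)$, then $kv\in(k,k^2)$, and $I(1,k;v,kv)\neq0$ by \eqref{linking}. But $kv=vb$ with $b=v^{-1}kv$ in the finite set $K$. This contradicts \eqref{finite}.
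\end{proof}

\subsection{The bivector}

\begin{lemma}\label{foxbivector}
If $\Gamma$ is not amenable, then $\HH$ has a nonzero Poisson bivector.
\end{lemma}

\begin{proof}
For edges $e=(x,s)$ and $e'=(y,t)$, put $I(e,e')=I(x,xs;y,yt)$. This matrix is skew-symmetric and $\Gamma$-invariant. By \eqref{finite}, its rows have a bounded number of nonzero entries. So it defines a bounded skew-adjoint operator $\mathbf I$ on $\ell^2(E)$. Each column of $\mathbf I$ is the differential of a function, by additivity. Hence $\mathbf I$ takes values in $dD$, and it vanishes on the orthogonal complement of $dD$. We shall prove that the bivector $\Pi=P\,\mathbf I|_\HH$ is nonzero and Poisson.

Let $\varphi$ be a bounded function of the path $X$ with $\EE\varphi=0$. Let $\alpha_\varphi(e)$ be the expectation of $\varphi$ times the number of passages of $X$ through the edge $e$. Then $|\alpha_\varphi(x,s)|\leq\|\varphi\|_\infty G(x)$, so that $\alpha_\varphi\in\ell^2(E)$. Summing along the path gives
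$$
\langle\alpha_\varphi,df\rangle=\EE\big(\varphi\,\widehat f\,\big)\qquad\text{for all }f\in D .
$$
In particular, $\alpha_\varphi$ is orthogonal to $d\ell^2\Gamma$, and so $\alpha_\varphi-P\alpha_\varphi$ is orthogonal to $dD$. If $\varphi$ is a function on $B$, then $P\alpha_\varphi=J^*\varphi$.

Let $X'$ be an independent copy of $X$. Consider the double series
$$
\iota(X,X')=\sum_{m,n\geq0}I(X_m,X_{m+1};X'_n,X'_{n+1}).
$$
Since $G\in\ell^2\Gamma$, the sum of the absolute values of its terms has finite expectation. So almost surely it has finitely many nonzero terms, and $\iota(X,X')=\sigma(X_m,X'_n)$ for all large $m,n$. Moreover, the expected number of pairs $(m,n)$ with $X_m=X'_n$ is $\|G\|^2<\infty$, and each walk visits $1$ finitely often. Therefore $\iota=\pm1$ almost surely. For three independent walks $X^1,X^2,X^3$, write $\iota_{kl}=\iota(X^k,X^l)=-\iota_{lk}$. By \eqref{YB}, almost surely
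\begin{equation}\label{three}
\iota_{12}\iota_{13}+\iota_{23}\iota_{21}+\iota_{31}\iota_{32}=1 .
\end{equation}

For any two bounded functions $\varphi,\psi$ of the path with zero expectation, we have
$$
\EE\big(\psi(X)\varphi(X')\,\iota(X,X')\big)=\langle\alpha_\psi,\mathbf I\alpha_\varphi\rangle=\langle P\alpha_\psi,\Pi P\alpha_\varphi\rangle .
$$
If $\Pi=0$, this forces $\iota(X,X')=a(X)-a(X')$ for some function $a$. Then $\iota_{12}+\iota_{23}+\iota_{31}=0$, which is impossible for three odd integers. So $\Pi\neq0$.

Now let $\varphi\in L^2_0$ be bounded. By \eqref{Isigma}, we have $\mathbf I\alpha_\varphi=dF_\varphi$, where
$$
F_\varphi(x)=\EE\big(\varphi(X')\lim_n\sigma(x,X'_n)\big).
$$
The limit exists almost surely, by \eqref{finite} and the transience of $X'$. Thus $\Pi J^*\varphi=[F_\varphi]$, and $A\varphi$ differs from $\widehat{F_\varphi}$ by a constant. By dominated convergence, $\widehat{F_\varphi}(X)$ is the expectation of $\varphi(X')\,\iota(X,X')$ with respect to $X'$. Hence the left-hand side of \eqref{jacobi} equals
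$$
\EE\Big(\varphi_1(X^1)\varphi_2(X^2)\varphi_3(X^3)\,\big(\iota_{12}\iota_{13}+\iota_{23}\iota_{21}+\iota_{31}\iota_{32}\big)\Big).
$$
By \eqref{three} and independence, this is $\prod_k\int\varphi_k=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}
Suppose that $\kk\Gamma$ has a quasi-Poisson Fox pairing and that $\Gamma$ is not cyclic. By Lemma~\ref{ends}, $\Gamma$ has more than one end and no nontrivial finite normal subgroup. If $\Gamma$ is amenable, then it has exactly two ends. A two-ended group maps onto $\ZZ$ or $\ZZ/2*\ZZ/2$ with finite kernel, so $\Gamma=\ZZ/2*\ZZ/2$. If $\Gamma$ is not amenable, then it is Fuchsian by Lemma~\ref{foxbivector} and Theorem~\ref{thmC}. Having more than one end, it is a free product of cyclic groups.

Conversely, $\ZZ/n_1*\cdots*\ZZ/n_m$ with $n_1,\dots,n_m\geq0$ is the group of a weighted surface in the sense of \cite[Section 10]{MT}. One takes a disk with $m$ holes of weights $n_1,\dots,n_m$ and a base point on the outer boundary. It is shown there that the skew-symmetrized homotopy intersection form descends to a quasi-Poisson Fox pairing in the algebra of this group. \qed

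\section{Applications}\label{applications}

\subsection{Manifolds with the Lefschetz property}
Let $Y$ be a closed connected oriented Riemannian manifold of dimension $n\geq2$. Denote by $\HH^1(\widetilde Y)$ the Hilbert space of square-integrable harmonic $1$-forms on its universal cover.

\begin{corol}\label{lefschetz}
Suppose that $\HH^1(\widetilde Y)\neq0$ and that, for some closed $(n-2)$-form $\Theta$ on $Y$, the form
$$
(\alpha,\beta)\longmapsto\int_{\widetilde Y}\alpha\wedge\beta\wedge\Theta
$$
induces an isomorphism of $\HH^1(\widetilde Y)$ onto its dual. Then the quotient of $\pi_1(Y)$ by some finite normal subgroup is a cocompact Fuchsian group.
\end{corol}

\begin{proof}
Put $\Gamma=\pi_1(Y)$. The $L^2$ de Rham theorem \cite{Do} gives a bounded isomorphism $\HH^1(\widetilde Y)\cong\overline H^1(\Gamma;\ell^2\Gamma)$. Under it, the displayed form becomes $\pm\omega_z$, where $z$ is the image in $H_2(\Gamma;\RR)$ of the Poincar\'e dual of $[\Theta]$. Now apply Theorem~\ref{thmA}.
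\end{proof}

If $\Theta$ is the $(n/2-1)$-st power of a symplectic form on $Y$, then the hypothesis on $\Theta$ is the $L^2$ hard Lefschetz property in degree one. It holds for K\"ahler manifolds. Indeed, the complex structure $\mathcal J$ then preserves $\HH^1(\widetilde Y)$, and $\int\alpha\wedge\mathcal J\alpha\wedge\Theta$ is a fixed nonzero multiple of $\|\alpha\|^2$. We thus recover the theorem of Gromov \cite{Gr}.

\subsection{Maps from surfaces}

\begin{corol}
Let $\pi$ be the fundamental group of a closed oriented surface of genus at least $2$, and let $\Gamma$ be a finitely generated group with $b_1^{(2)}(\Gamma)>0$. Suppose that a homomorphism $p:\pi\to\Gamma$ induces a bijection
$$
p^*:\overline H^1(\Gamma;\ell^2\Gamma)\longrightarrow\overline H^1(\pi;\ell^2\Gamma).
$$
Then the quotient of $\Gamma$ by some finite normal subgroup is a cocompact Fuchsian group.
\end{corol}

\begin{proof}
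The map $p^*$ is a bounded bijection of Hilbert spaces, hence an isomorphism. The form defined by the fundamental class $[\pi]$ is symplectic on its target, by the implication (i)$\Rightarrow$(ii) of Theorem~\ref{thmA} applied to $\pi$. Its pull-back is $\omega_z$ with $z=p_*[\pi]$. So condition (iii) holds for $\Gamma$.
\end{proof}

\subsection{Remarks}
1. The proof of (i)$\Rightarrow$(ii) in Section~\ref{proofA} applies to every orientable Poincar\'e duality group of dimension two over $\RR$. So Theorem~\ref{thmA} includes the case $b_1^{(2)}>0$ of the orientable duality theorems of \cite{EM,EL,Bo}. Unlike the proofs in \cite{EM,EL}, ours relies on the convergence group theorem.

2. The hypothesis $b_1^{(2)}(\Gamma)>0$ cannot be omitted from Theorem~\ref{thmA}. By Hodge theory, condition (ii) holds for every K\"ahler group, for instance for $\ZZ^4$. For a finitely presented residually finite group, the hypothesis means that the first Betti numbers of the groups $\Gamma_n$ of Section~\ref{symplectic} grow linearly with the index, as they do for hyperbolic surfaces.

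3. The uniform bound in (iv) is used in an essential way in Lemma~\ref{approx}. We do not know whether it suffices to assume that $\omega_z$ is nondegenerate at each finite-dimensional representation separately.

4. Theorem~\ref{thmB} fails in characteristic $2$. In that case the formula $\eta(a,b)=(a-1)(b-1)$ for $a,b\in\Gamma$ defines a quasi-Poisson Fox pairing for every group; compare \cite[Section 7.4]{MT}.

\end{document}
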